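\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Hp}{\C_+}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
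\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\unit}{\operatorname{unit}}
\allowdisplaybreaks
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=*,itemsep=4pt}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Explicit phase and sharp weights for the cubic NLS]
{An explicit asymptotic phase in $L^2$ and the sharp weight for
modified scattering of the 1D defocusing cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 34L40}
\keywords{1D defocusing cubic NLS, modified scattering, logarithmic weights,
nonlinear Fourier transform}

\begin{document}
\begin{abstract}
We give a closed formula for the long-time behavior, in the $L^2$ norm,
of every finite-mass solution of the one-dimensional defocusing cubic
nonlinear Schr\"odinger equation. It holds in both Fourier and physical
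coordinates, uniformly on compact sets of data. The phase correction is
a single integral of the logarithmic transmission moduli of spatial
truncations of the initial datum. We deduce that classical modified
scattering holds, at any mass and without regularity, whenever
\[
 \log(e+|x|)\,u_0\in L^2(\R).
\]
This weight is optimal: for every even monotone weight which does not
dominate the logarithm, classical modified scattering fails generically.
The weight $\log^{1/2}(e+|x|)$ is optimal, in the same sense, for a
nonlocal correction which depends only on the final amplitude. Finally,
we exhibit a continuum of distinct smooth solutions with the same
classical final state.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of solutions to
\begin{equation}\label{eq:nls}
\begin{cases}
 \ii\partial_t u+\partial_x^2u=2|u|^2u,\\
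 u(0,x)=u_0(x),\qquad u_0\in L^2(\R),
\end{cases}
\qquad (t,x)\in\R\times\R.
\end{equation}
A well localized solution behaves like a free wave with a phase
correction proportional to $\log t$. Chen \cite{Chen} recently showed
that this description can fail in $L^2$. We address the two questions
which this raises: what is the correct phase for a general datum, and
how much localization does the classical phase require?

\subsection{The defocusing cubic equation}

By \cite{Tsutsumi}, equation \eqref{eq:nls} generates a global flow
$S(t)$ on $L^2(\R)$, and each $S(t)$ is continuous and preserves the
norm. The flow also preserves the Schwartz class $\Sch$. From now on
$u$ denotes an initial datum and $S(t)u$ the solution. With
$\widehat u(\xi)=(2\pi)^{-1/2}\int e^{-\ii x\xi}u(x)\dd x$, its Fourier
profile and its ray profile are
\begin{equation}\label{eq:profiles}
 F_u(t,\xi)=e^{\ii t\xi^2}\widehat{S(t)u}(\xi),\qquad
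 G_u(t,z)=\sqrt{2t}\,e^{-\ii tz^2}(S(t)u)(2tz).
\end{equation}
Both have norm $\|u\|_2$. Fourier inversion gives the standard relation
\begin{equation}\label{eq:fresnel}
 e^{\ii\pi/4}G_u(t)=e^{-\ii(4t)^{-1}\partial_z^2}F_u(t).
\end{equation}

\subsection{Long-range scattering}

The datum $u$ has \emph{classical modified scattering} if, for some
$W\in L^2$,
\begin{equation}\label{eq:classical}
 \bigl\|F_u(t)-We^{-\ii|W|^2\log t}\bigr\|_2\longrightarrow0.
\end{equation}
The logarithmic phase goes back to Zakharov and Manakov \cite{ZM}.
For small weighted data, modified scattering is due to Hayashi and
Naumkin \cite{HN}; other proofs are given in \cite{LS,KP,IT}. Deift and
Zhou \cite{DZ03} treated all $u\in H^1$ with $xu\in L^2$ by their
steepest descent method \cite{DZ93}, and a sharper remainder is obtained
in \cite{DMM}. All these results use a power weight of order greater
than $1/2$. In the opposite direction, solutions with a prescribed
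final state $W$ were constructed by Ozawa \cite{Ozawa} for small $W$,
and for large $W$ by Kawamoto and Mizutani \cite{KM} and by Shen and Wu
\cite{ShenWu}. The last work allows any $W\in H^s$ with $s>1/2$.

The closest earlier work is \cite{Chen}, which contains two main results.
First, there is a real $u\in L^1\cap\bigcap_mH^m$ with $xu\notin L^2$
for which \eqref{eq:classical} fails. Second, for every $u\in L^2$ one
has $G_u(t)=\sqrt{\rho_u}\,\Phi_u(t)+o_{L^2}(1)$, where $\rho_u$ is the
conserved density defined below and $|\Phi_u|=1$. The function $\Phi_u$
is the output of a procedure: one regularizes the datum, solves a family
of time-dependent inverse problems on spectral intervals, averages over
the endpoints, and selects among the resulting candidates. No closed
expression for $\Phi_u$ is obtained there unless $u\in H^1$ and
$xu\in L^2$, and the general statement concerns only the ray profile.

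\subsection{Statement of the results}

We write the Zakharov--Shabat system so that its spectral parameter is
the frequency:
\begin{equation}\label{eq:zs}
 \partial_xY=\begin{pmatrix}\ii\lambda/2&u\\ \bar u&-\ii\lambda/2\end{pmatrix}Y.
\end{equation}
Let $u$ have compact support. The solution which equals
$(0,e^{-\ii\lambda x/2})^{\mathrm T}$ on the left of the support equals
$(b_u(\lambda)e^{\ii\lambda x/2},a_u(\lambda)e^{-\ii\lambda x/2})^{\mathrm T}$
on its right. The pair $(a_u,b_u)$ extends by continuity to all
$u\in L^2$; see Lemma~\ref{lem:extension}. On the real axis put
\begin{equation}\label{eq:rho}
 r_u=\frac{b_u}{a_u},\qquad
 \rho_u=\frac1\pi\log|a_u|=-\frac1{2\pi}\log(1-|r_u|^2).
\end{equation}
Then $\rho_u\geq0$ and $\int\rho_u=\|u\|_2^2$. With $\unit(c)=c/|c|$ and
$\unit(0)=1$, define
\begin{equation}\label{eq:V}
 V_u=\sqrt{\rho_u}\;2^{-\ii\rho_u}\unit\bigl(b_u\,\Gamma(1+\ii\rho_u)\bigr).
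\end{equation}
Let $u^{[X]}=u\one_{[-X,X]}$, let $\rho_u^{[X]}$ be the density of
$u^{[X]}$, and let $P_\beta(\xi)=\beta/[\pi(\xi^2+\beta^2)]$ be the
Poisson kernel. Our phase is
\begin{equation}\label{eq:Theta}
 \Theta_u(t,\xi)
 =2\int_{t^{-1/2}}^\infty\bigl(P_\beta*\rho_u^{[t\beta]}\bigr)(\xi)\,\frac{\dd\beta}\beta
 =\frac2\pi\int_{t^{-1/2}}^\infty\log\bigl|a_{u^{[t\beta]}}(\xi+\ii\beta)\bigr|\,\frac{\dd\beta}\beta .
\end{equation}
The integral converges for every $\xi$, because
$0\leq P_\beta*\rho_u^{[X]}\leq\|u\|_2^2/(\pi\beta)$.

\begin{theorem}[Explicit modified scattering in $L^2$]\label{thm:main}
For every $u\in L^2(\R)$, the following hold as $t\to+\infty$.
\begin{enumerate}
\item The Fourier profile satisfies
\begin{equation}\label{eq:main-F}
 \bigl\|F_u(t)-V_ue^{-\ii\Theta_u(t)}\bigr\|_2\longrightarrow0.
\end{equation}
\item The ray profile satisfies
\begin{equation}\label{eq:main-G}
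 \bigl\|e^{\ii\pi/4}G_u(t)-V_ue^{-\ii\Theta_u(t)}\bigr\|_2\longrightarrow0.
\end{equation}
\end{enumerate}
Both limits are uniform for $u$ in a compact subset of $L^2(\R)$.
\end{theorem}

Two simplifications lead from $\Theta_u$ to the classical phase. The
first omits the truncation. For $\varrho\in L^1$ set
\begin{equation}\label{eq:Psi}
 \Psi_t[\varrho]=2\int_{t^{-1/2}}^\infty P_\beta*\varrho\,\frac{\dd\beta}\beta.
\end{equation}
We say that $u$ has \emph{nonlocal modified scattering} if, for some
$W\in L^2$,
\begin{equation}\label{eq:nonlocal}
 \bigl\|F_u(t)-We^{-\ii\Psi_t[|W|^2]}\bigr\|_2\longrightarrow0.
\end{equation}
The second simplification replaces $\Psi_t[\varrho]$ by $\varrho\log t$
plus a function independent of time. Each of the two steps costs half a
power of the logarithm in the weight.

\begin{theorem}[Logarithmic localization]\label{thm:weights}
Let $u\in L^2(\R)$.
\begin{enumerate}
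\item Classical modified scattering holds if and only if
$e^{\ii(\rho_u\log t-\Theta_u(t))}$ converges in $L^2(\rho_u\dd\xi)$.
\item Suppose that
\begin{equation}\label{eq:tail}
 \log X\int_{|x|>X}|u|^2\dd x\longrightarrow0\qquad(X\to\infty),
\end{equation}
as is the case when $\log^{1/2}(e+|x|)u\in L^2$. Then \eqref{eq:nonlocal}
holds with $W=V_u$.
\item If $\log(e+|x|)u\in L^2$, then
$\Omega_u=\lim_{t\to\infty}(\rho_u\log t-\Psi_t[\rho_u])$ exists in
$L^1_{\mathrm{loc}}$, and \eqref{eq:classical} holds with
$W=V_ue^{\ii\Omega_u}$.
\end{enumerate}
\end{theorem}

By a \emph{weight} we mean an even function $w:\R\to[1,\infty)$ which is
nondecreasing on $[0,\infty)$. It defines the Hilbert space
$L^2_w=\{u:wu\in L^2\}$ and the Fr\'echet space
\[
 \mathcal E_w=\{u\in C^\infty(\R):w\,\partial_x^ku\in L^1\cap L^2
 \text{ for all }k\geq0\}.
\]

\begin{theorem}[Optimality of the weights]\label{thm:sharp}
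Let $w$ be a weight, and let $\mathcal X$ be $L^2_w$, $\mathcal E_w$, or
the subspace of real-valued functions in one of them.
\begin{enumerate}
\item If $\liminf_{X\to\infty}w(X)/\log X=0$, the data with classical
modified scattering form a meager subset of $\mathcal X$.
\item If $\liminf_{X\to\infty}w(X)/\sqrt{\log X}=0$, the data with
nonlocal modified scattering form a meager subset of $\mathcal X$.
\end{enumerate}
Consequently \eqref{eq:classical} holds throughout $L^2_w$ if and only if
$w\gtrsim\log(e+|x|)$, and \eqref{eq:nonlocal} holds throughout $L^2_w$
if and only if $w\gtrsim\log^{1/2}(e+|x|)$.
\end{theorem}

Theorem~\ref{thm:weights} covers data which decay like $1/|x|$. In this
range the final state no longer determines the solution.

\begin{corollary}[Distinct solutions with one final state]\label{cor:nonunique}
For each $M>0$ there are distinct real smooth functions $u_\theta$,
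$0\leq\theta\leq1$, with $u_\theta(x)=O(1/|x|)$ and $\|u_\theta\|_2=M$,
which all satisfy \eqref{eq:classical} with the same $W$. In particular,
$\|S(t)u_\theta-S(t)u_{\theta'}\|_2\to0$ for all $\theta,\theta'$.
\end{corollary}

\subsection{Comments on the results}

\noindent\textit{The meaning of the phase.}
Heuristically, two waves whose frequencies differ by $\beta$ shift each
other's phase when they cross, by an amount proportional to the mass of
the other wave divided by $\beta$. By time $t$ they can have crossed only
if their initial distance was $O(t\beta)$, and frequencies closer than
$t^{-1/2}$ have not yet separated. These are the two cutoffs in
\eqref{eq:Theta}. Theorem~\ref{thm:sharp}(2) shows that the spatial
cutoff cannot be dropped in $L^2$.

\smallskip
\noindent\textit{Comparison with \cite{Chen}.}
Theorem~\ref{thm:main} identifies Chen's phase $\Phi_u$, up to $o(1)$ in
$L^2(\rho_u\dd z)$, as $e^{-\ii\pi/4}\unit(V_u)e^{-\ii\Theta_u}$. This
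expression uses only the direct scattering problem at time zero. The
theorem also gives the asymptotics of the Fourier profile.
Theorem~\ref{thm:sharp}(1) with $w=1$ recovers, after rescaling, the
counterexample of \cite{Chen}. Together with Theorem~\ref{thm:weights}(3)
it locates the exact threshold and shows that failure below it is generic.

\smallskip
\noindent\textit{Borrowed ideas.}
No result of \cite{Chen} is assumed, but we use four ideas from it:
freezing the reflection at almost every frequency, the harmonic majorant
which makes this limit compact, the use of mass conservation to obtain
strong convergence, and the insertion of a small distant potential.
The parabolic cylinder model is that of Its \cite{Its} and Deift and Zhou
\cite{DZ93}. The extremal problem of Lemma~\ref{lem:extremal} is the
Dirac version of the reproducing kernel formula in the Faddeev--Marchenko
spaces of Volberg and Yuditskii \cite{VY}; see also \cite{GKPY,TT}. For
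the $L^2$ scattering transform and identities of the type in
Lemma~\ref{lem:mass}, see \cite{SW,Denisov,BD,BG}. That the transform is
not injective is known \cite{VY,TT,BG}. Our example for
Corollary~\ref{cor:nonunique} is a fiber of the Miura map, as described
in \cite{KPST}; what is new is its consequence for the dynamics.

\smallskip
\noindent\textit{Scope.}
The proofs use integrability and the defocusing sign, and they give no
rate of convergence. Corollary~\ref{cor:nonunique} is compatible with the
uniqueness statement of \cite{ShenWu}, which assumes $W\in H^s$ with
$s>1/2$ and a polynomial rate.

\subsection{Strategy of the proof}

Let $A$ be the coefficient $a$ of the part of $S(t)u$ to the right of the
point $2tz$. A local analysis expresses the phase of $G_u(t,z)$ through
the argument of $A$ at $z+\ii Nt^{-1/2}$, with $N$ large. This argument is
a singular integral over about $\log t$ dyadic frequency scales. An error
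$o(1)$ on each scale is therefore insufficient: the errors must be summable.

The main new ingredient is Proposition~\ref{prop:transport}. We attach to
a potential a function $K(x,\lambda)$, decreasing in $x$, which measures
the mass near frequency $\Re\lambda$ lying to the right of $x$. It is the
value of an extremal problem in which time enters only through
$r_ue^{\ii(\lambda x-\lambda^2t)}$. By multiplying an extremizer by a
Gaussian, we show that $K$ moves along free trajectories, up to an error
which decays like a power of $\sqrt t\,|\Re\lambda-z|$. The estimate
depends only on the maximal function of $\rho_u$ at $z$. It turns the
argument of $A$ into an integral against one positive measure built from
the initial datum. The even part of the resulting kernel produces
$\Theta_u$. The odd part produces $\arg a_u$, up to the Hilbert transform
of a function which is small in $L^1$.

Section~\ref{sec:spectral} introduces $K$, and Section~\ref{sec:phase}
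computes the argument of $A$. Section~\ref{sec:strong} proves
Theorem~\ref{thm:main}. Section~\ref{sec:weights} proves
Theorem~\ref{thm:weights} and Corollary~\ref{cor:nonunique}, and
Section~\ref{sec:failure} proves Theorem~\ref{thm:sharp}. The appendix
checks our constants against the classical formula.

\subsection{Notation}

The Hardy spaces of the upper and lower half-planes are $H^2_\pm$, and
$\Pi_\pm$ are the orthogonal projections of $L^2(\R)$ onto them. The
Hilbert transform $\cH$ is normalized by
\[
 \cH P_\beta=Q_\beta,\qquad Q_\beta(\xi)=\frac{\xi}{\pi(\xi^2+\beta^2)},
\]
and $\cM$ is the centered Hardy--Littlewood maximal operator. Both are
bounded on $L^2$ and of weak type $(1,1)$ \cite{Stein}. Since
$|\partial_\beta P_\beta|\leq P_\beta/\beta$, we have
\begin{equation}\label{eq:poisson-step}
 \|P_{\beta+h}-P_\beta\|_1\leq h/\beta.
\end{equation}
Convergence in measure always means local convergence in measure. It is
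metrized by $[\phi]=\int\min\{1,|\phi|\}P_1\dd\xi$. We often use the fact
that if $\phi_n\to\phi$ in measure and
$\limsup\|\phi_n\|_2\leq\|\phi\|_2<\infty$, then $\phi_n\to\phi$ in $L^2$.

\section{The scattering transform and the distribution of mass}
\label{sec:spectral}

We recall the classical direct theory and its extension to $L^2$. We then
introduce the function which locates the mass in both position and frequency.

\subsection{Half-line functions and the jump relation}

Let $u\in L^1\cap L^2$ and $\Im\lambda\geq0$. Write the Jost solutions of
\eqref{eq:zs} as
\[
 e^{\ii\lambda x/2}A(x,\lambda)\begin{pmatrix}1\\f(x,\lambda)\end{pmatrix},
 \qquad
 e^{-\ii\lambda x/2}B(x,\lambda)\begin{pmatrix}g(x,\lambda)\\1\end{pmatrix},
\]
with $(A,f)\to(1,0)$ as $x\to+\infty$ and $(B,g)\to(1,0)$ as $x\to-\infty$.
The facts listed in this subsection are standard; see
\cite[Part~I, Chapter~I]{FT}, \cite[\S3]{DZ03}, and \cite{Denisov,BD,BG}.

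For fixed $x$, the four functions are analytic in $\Hp$ and are continuous
and bounded on its closure, with $|A|,|B|\geq1$ and $|f|,|g|<1$. Moreover
\begin{equation}\label{eq:splice}
 A(x,\cdot)=a_{u\one_{(x,\infty)}},\qquad
 B(x,\cdot)=a_{u\one_{(-\infty,x)}},\qquad a=AB(1-fg).
\end{equation}
On the real axis $|a|^2-|b|^2=1$, $|A|^{-2}=1-|f|^2$ and
$|B|^{-2}=1-|g|^2$. With $R=r(\lambda)e^{\ii\lambda x}$, the definition of
$a$ and $b$ reads
\begin{equation}\label{eq:jump}
 \overline{Af}+RA=Bg/a,\qquad \bar A+RAf=B/a.
\end{equation}
The outer representation and the trace formula are
\begin{equation}\label{eq:outer}
 \log a(\alpha+\ii\beta)=\pi\bigl((P_\beta+\ii Q_\beta)*\rho_u\bigr)(\alpha),
 \qquad \int\rho_u=\|u\|_2^2.
\end{equation}
By \eqref{eq:splice} they also apply to $A$ and $B$, and they fix the
branches of the logarithms. For $u\in\Sch$,
\begin{equation}\label{eq:evolution}
 a_{S(t)u}=a_u,\qquad r_{S(t)u}(\lambda)=e^{-\ii\lambda^2t}r_u(\lambda).
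\end{equation}

The system \eqref{eq:zs} is equivalent to
\begin{equation}\label{eq:riccati}
 \partial_x\log A=uf,\qquad \partial_xf=-\ii\lambda f+\bar u-uf^2.
\end{equation}
For $\beta=\Im\lambda>0$ it follows that
\begin{equation}\label{eq:volterra}
 f(x)=-\int_x^\infty e^{\ii\lambda(y-x)}(\bar u-uf^2)(y)\dd y,\qquad
 |f(x)|\leq2\int_x^\infty e^{-\beta(y-x)}|u(y)|\dd y.
\end{equation}
The pair $(B,g)$ of $u$ at $x$ is the pair $(A,f)$ of $-\bar u(-\cdot)$ at
$-x$. Hence each estimate for $f$ has a mirror image for $g$.

Finally, the transfer matrix
$\sT_u=\bigl(\begin{smallmatrix}\bar a&b\\ \bar b&a\end{smallmatrix}\bigr)$
satisfies $\sT_{u_1+u_2}=\sT_{u_2}\sT_{u_1}$ on $\R$ when $u_1$ is
supported to the left of $u_2$. In that case
\begin{equation}\label{eq:composition}
 a_{u_1+u_2}=a_{u_1}a_{u_2}+b_{u_1}\overline{b_{u_2}}.
\end{equation}
Translating a potential by $X$ preserves $a$ and multiplies $b$ by
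$e^{-\ii\lambda X}$.

\subsection{Square-integrable potentials}

The continuity in the next lemma is known
\cite[Propositions~4.10 and~4.11]{BG}. We include a short proof, which
also gives the tail bound needed in Section~\ref{sec:weights}.

\begin{lemma}[Extension of the scattering data]\label{lem:extension}
The map $u\mapsto(a_u,b_u)$ extends to $L^2$ with the following properties.
\begin{enumerate}
\item If $u_n\to u$ in $L^2$, then $(a_{u_n},b_{u_n})\to(a_u,b_u)$ in
measure, $\rho_{u_n}\to\rho_u$ in $L^1$, and $V_{u_n}\to V_u$ in $L^2$.
For fixed $t>0$, $\Theta_{u_n}(t)\to\Theta_u(t)$ uniformly.
\item One has $\int\rho_u=\|u\|_2^2$ and
$a_u=\exp(\pi\rho_u+\ii\pi\cH\rho_u)$ almost everywhere.
\item If $\rho_\pm$ are the densities of $u\one_{\{\pm x>X\}}$, then
\begin{equation}\label{eq:tail-pointwise}
 |\rho_u-\rho_u^{[X]}|\leq\rho_++\rho_-+\sqrt{\rho_+}+\sqrt{\rho_-}.
\end{equation}
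\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1,u_2\in L^1\cap L^2$ be supported on opposite sides of a point, in
either order. By \eqref{eq:composition}, the ratio
$|a_{u_1+u_2}/a_{u_1}|$ lies between the reciprocal numbers
$|a_{u_2}|(1\pm|r_{u_2}|)$, and it is at most
$|a_{u_2}|(1+|r_{u_1}r_{u_2}|)$. Since $|r|^2\leq2\pi\rho$, we get
\begin{equation}\label{eq:two-pieces}
 |\rho_{u_1+u_2}-\rho_{u_1}|\leq\rho_{u_2}+\sqrt{\rho_{u_2}},\qquad
 \rho_{u_1+u_2}\leq2(\rho_{u_1}+\rho_{u_2}).
\end{equation}

Now let $u_n\in L^1\cap L^2$ converge in $L^2$. Cut at $\pm X$ and factor
$\sT_{u_n}=\sT_{n,+}\sT_{u_n^{[X]}}\sT_{n,-}$. The middle factor converges
uniformly as $n\to\infty$ by Gronwall's inequality. By the trace formula
it is bounded in measure, uniformly in $n$ and $X$. By \eqref{eq:outer}
and the weak type of $\cH$, the other two factors tend to the identity in
measure as $X\to\infty$, uniformly in $n$. Thus $\sT_{u_n}$ is Cauchy in
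measure. Also $\rho_{u_n}\leq4(\rho_{u_n}^{[X]}+\rho_{n,+}+\rho_{n,-})$.
The first term converges in $L^1$ by Scheff\'e's lemma, and the other two
have uniformly small integrals when $X$ is large. Vitali's theorem shows
that $\rho_{u_n}$ converges in $L^1$. This defines a continuous extension,
and (2) and (3) follow from \eqref{eq:outer} and \eqref{eq:two-pieces} by
passing to the limit.

The function $V_u$ depends pointwise and continuously on $b_u$, and
$\|V_u\|_2=\|u\|_2$. This gives its continuity in $L^2$. The continuity of
$\Theta_u(t)$ follows from dominated convergence in \eqref{eq:Theta}.
\end{proof}

\subsection{A monotone mass function}

For $u\in L^1\cap L^2$ and $\lambda\in\Hp$ define
\begin{equation}\label{eq:K}
 E(x,\lambda)=-\tfrac12\log(1-|f(x,\lambda)|^2)\geq0,\qquad
 K(x,\lambda)=\log|A(x,\lambda)|-E(x,\lambda).
\end{equation}
The function $\log|A|$ need not be monotone in $x$. The correction $E$
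makes it so, and is controlled by the mass near $x$.

\begin{lemma}[Monotonicity and almost additivity]\label{lem:mass}
Let $u\in L^1\cap L^2$ and $\beta>0$.
\begin{enumerate}
\item For each $\lambda\in\Hp$, the function $K(\cdot,\lambda)$ is
absolutely continuous and decreases from $\log|a(\lambda)|$ at $-\infty$
to $0$ at $+\infty$.
\item For every $x\in\R$,
\begin{equation}\label{eq:E}
 \frac1\pi\int_\R E(x,\alpha+\ii\beta)\dd\alpha
 \leq\int_x^\infty e^{-2\beta(y-x)}|u(y)|^2\dd y.
\end{equation}
\item If $\rho_{<x}$ and $\rho_{>x}$ are the densities of the two parts of
$u$ cut at $x$, then
\begin{equation}\label{eq:split}
 \|P_\beta*(\rho_u-\rho_{<x}-\rho_{>x})\|_1
 \leq\int_\R e^{-2\beta|y-x|}|u(y)|^2\dd y.
\end{equation}
This inequality remains true for all $u\in L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\alpha+\ii\beta$. From \eqref{eq:riccati},
$\partial_x\log|A|=\Re(uf)$ and
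$\partial_x|f|^2=2\beta|f|^2+2(1-|f|^2)\Re(uf)$. Therefore
\[
 \partial_xK=-\frac{\beta|f|^2}{1-|f|^2}\leq-2\beta E.
\]
By \eqref{eq:volterra}, $f\to0$ as $x\to\pm\infty$, and (1) follows.

The last display says that
$\partial_xE-2\beta E\geq\partial_x\log|A|$. Multiply by
$e^{-2\beta x}$ and integrate by parts to obtain
\[
 E(x)\leq\log|A(x)|-2\beta\int_x^\infty e^{-2\beta(y-x)}\log|A(y)|\dd y.
\]
By \eqref{eq:outer},
$\int\log|A(y,\alpha+\ii\beta)|\dd\alpha=\pi\int_y^\infty|u|^2$.
Integration in $\alpha$ gives \eqref{eq:E}.

By \eqref{eq:splice}, the function on the left of \eqref{eq:split} is
$\pi^{-1}\log|1-fg|$ at height $\beta$. We have
\[
 \bigl|\log|1-fg|\bigr|\leq-\log(1-|f||g|)
 \leq-\tfrac12\log(1-|f|^2)-\tfrac12\log(1-|g|^2).
\]
Apply \eqref{eq:E} and its mirror image. The extension to $L^2$ follows
from Lemma~\ref{lem:extension}.
\end{proof}

\section{Construction of the asymptotic phase}
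\label{sec:phase}

In this section the data are Schwartz functions, but no estimate depends
on their Schwartz seminorms or on $1-\|r\|_\infty$. A subscript $t$ on
$A$, $E$ or $K$ refers to the potential $S(t)u$.

\subsection{An extremal problem}

For $|R|\leq1$ and $\Phi,\Xi\in L^2\times L^2$ define the Hermitian form
\[
 \langle\Phi,\Xi\rangle_R=\int_\R
 \Phi_1\,\overline{(\Xi_1+\bar R\,\Xi_2)}
 +\Phi_2\,\overline{(\Xi_2+R\,\Xi_1)}\dd\lambda.
\]
The integrand of $\|\Phi\|_R^2=\langle\Phi,\Phi\rangle_R$ satisfies
\begin{equation}\label{eq:form}
 (1-|R|^2)\max_j|\Phi_j|^2\leq
 |\Phi_1|^2+|\Phi_2|^2+2\Re(R\Phi_1\bar\Phi_2)
 \leq(|\Phi_1|+|\Phi_2|)^2.
\end{equation}

\begin{lemma}[The reproducing kernel]\label{lem:extremal}
Let $u\in\Sch$, $x\in\R$, $\lambda_0\in\Hp$ and
$R=r_u(\lambda)e^{\ii\lambda x}$. Then
\begin{equation}\label{eq:extremal}
 e^{K(x,\lambda_0)}=\sqrt{4\pi\Im\lambda_0}\;
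 \max\bigl\{|\Phi_1(\lambda_0)|:\Phi\in H^2_+\times H^2_-,\ \|\Phi\|_R\leq1\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k(\lambda)=\ii/[2\pi(\lambda-\bar\lambda_0)]$ be the reproducing
kernel of $H^2_+$ at $\lambda_0$. Write $A_*=A(x,\lambda_0)$ and
$f_*=f(x,\lambda_0)$, and put
\[
 \Xi_1=\bar A_*\,k\,A(1-\bar f_*f),\qquad
 \Xi_2=\bar A_*\,k\,\bar A(\bar f-\bar f_*).
\]
Clearly $\Xi_1\in H^2_+$. Also $\Xi_2\in H^2_-$, because the zero of
$f-f_*$ cancels the pole of $\bar k$ at $\lambda_0$. By \eqref{eq:jump},
\[
 \Xi_2+R\,\Xi_1=\bar A_*\,k\,\frac Ba(g-\bar f_*)\in H^2_+,\qquad
 \Xi_1+\bar R\,\Xi_2=k\,\bar m,\quad m=A_*\frac Ba(1-f_*g).
\]
The function $m$ is bounded and analytic in $\Hp$, and $m(\lambda_0)=1$ by
\eqref{eq:splice}. Hence
$\langle\Phi,\Xi\rangle_R=\int\Phi_1m\bar k=\Phi_1(\lambda_0)$ for all
$\Phi\in H^2_+\times H^2_-$. The maximum in \eqref{eq:extremal} is
therefore $\|\Xi\|_R$, and
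\[
 \|\Xi\|_R^2=\Xi_1(\lambda_0)=\frac{|A_*|^2(1-|f_*|^2)}{4\pi\Im\lambda_0}.
 \qedhere
\]
\end{proof}

\subsection{Transport of the mass function}

Fix $t>0$ and $z\in\R$, and let $h=t^{-1/2}$. By scaling and Galilean
invariance,
\begin{equation}\label{eq:rescale}
 v(\tau,y)=\sqrt t\,e^{-\ii(z\sqrt t\,y+z^2t\tau)}
 (S(t\tau)u)(2zt\tau+\sqrt t\,y)
\end{equation}
solves \eqref{eq:nls}. Substitution in \eqref{eq:riccati} shows that the
functions $A$, $|f|$ and $K$ of $v(\tau)$ at $(y,\zeta)$ equal those of
$S(t\tau)u$ at $(2zt\tau+\sqrt t\,y,\,z+h\zeta)$. Furthermore
\begin{equation}\label{eq:rescaled-data}
\begin{gathered}
 a_{v(\tau)}(\zeta)=a_u(z+h\zeta),\qquad
 r_{v(\tau)}(\zeta)=r_u(z+h\zeta)e^{-\ii\tau\zeta^2},\\
 v(1,y)=2^{-1/2}e^{\ii y^2/4}G_u(t,z+hy/2).
\end{gathered}
\end{equation}

A free wave of frequency $s$ which reaches $2tz$ at time $t$ starts from
$2t(z-s)$. The next proposition is a nonlinear version of this fact.

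\begin{proposition}[Transport along free trajectories]\label{prop:transport}
Let $u\in\Sch$, $t>0$ and $h=t^{-1/2}$, and suppose that
$\cM\rho_u(z)\leq\Lambda$. For $s\in\R$ put $y=2t(z-s)$. Then
\begin{equation}\label{eq:transport}
 K_0(y+\tfrac12|y|,s+\ii h)-\varepsilon
 \leq K_t(2tz,s+\ii h)
 \leq K_0(y-\tfrac12|y|,s+\ii h)+\varepsilon,
\end{equation}
where $\varepsilon=C_\Lambda(1+|z-s|/h)^{-1/10}$ and $C_\Lambda$ depends
only on $\Lambda$.
\end{proposition}

\begin{proof}
The transformation \eqref{eq:rescale} preserves the hypothesis and reduces
us to $t=1$ and $z=0$. Put $D=|s|$ and $\lambda_0=s+\ii$. In the Poisson
integral \eqref{eq:outer}, the interval $[-2|\alpha|,2|\alpha|]$ contributes
at most $4\Lambda|\alpha|/\beta$. On its complement the kernel is bounded
by the even decreasing function $\beta/(\xi^2/4+\beta^2)$, whose integral
is $2\pi$. Thus
\begin{equation}\label{eq:a-growth}
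 0\leq\log|a(\alpha+\ii\beta)|\leq7\Lambda(1+|\alpha|/\beta).
\end{equation}
By Lemma~\ref{lem:mass}(1), the three values of $K$ in
\eqref{eq:transport} lie in $[0,7\Lambda(1+D)]$. We may therefore assume
that $D$ is larger than a constant depending on $\Lambda$.

We prove that
\begin{equation}\label{eq:one-sided}
 K':=K_{\tau'}(x',\lambda_0)\leq K+2D^{-1/10},\qquad K:=K_\tau(x,\lambda_0),
\end{equation}
in the two cases
\[
 (\tau,x;\tau',x')=(0,-2s-D;\,1,0),\qquad
 (\tau,x;\tau',x')=(1,0;\,0,-2s+D).
\]
These give the two halves of \eqref{eq:transport}. By \eqref{eq:evolution},
the symbols in Lemma~\ref{lem:extremal} are
$R=re^{\ii(\lambda x-\lambda^2\tau)}$ and $R'=Re^{\ii\varphi}$, where in
both cases
\[
 \varphi(\lambda)=\varphi(s)+D(\lambda-s)\pm(\lambda-s)^2,\qquad\varphi(s)\in\R.
\]
Let $\Phi$ be an extremizer for $R'$, so that $\|\Phi\|_{R'}=1$ and
$\sqrt{4\pi}|\Phi_1(\lambda_0)|=e^{K'}$. Write
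$a^\sharp(\lambda)=\overline{a(\bar\lambda)}$. Since $1-|r|^2=|a|^{-2}$,
\eqref{eq:form} shows that $\Phi_1/a\in H^2_+$ and
$\Phi_2/a^\sharp\in H^2_-$ have norms at most one. Define
\[
 \chi(\lambda)=\exp\bigl(-D^{-4/5}(\lambda-s)^2+\ii D^{-1/10}(\lambda-s)\bigr),
 \qquad \Xi=(\chi\Phi_1,\ \chi e^{-\ii\varphi}\Phi_2).
\]
On the real axis the integrand of $\|\Xi\|_R^2$ is $|\chi|^2$ times the
nonnegative integrand of $\|\Phi\|_{R'}^2$. Hence
\begin{equation}\label{eq:competitor}
 \|\Xi\|_R\leq1,\qquad
 \sqrt{4\pi}\,|\Xi_1(\lambda_0)|\geq\exp(K'-D^{-1/10}).
\end{equation}

It remains to show that $\Xi$ is very close to $H^2_+\times H^2_-$. We
estimate it away from the real axis, where \eqref{eq:a-growth} controls
$a$. On the line $\lambda=s+\eta+\ii D^{3/5}$, $\eta\in\R$,
\begin{align*}
 \log|\chi a|
 &\leq D^{2/5}-D^{-4/5}\eta^2-D^{1/2}+7\Lambda\bigl(1+(D+|\eta|)D^{-3/5}\bigr)\\
 &\leq-D^{1/2}+C_\Lambda D^{2/5}.
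\end{align*}
On the line $\lambda=s+\eta-\ii D^{1/10}$,
\begin{align*}
 \log|\chi e^{-\ii\varphi}a^\sharp|
 &\leq2-D^{-4/5}\eta^2-D^{11/10}+2D^{1/10}|\eta|
      +7\Lambda\bigl(1+(D+|\eta|)D^{-1/10}\bigr)\\
 &\leq-D^{11/10}+C_\Lambda D.
\end{align*}
In both estimates we used $c|\eta|-D^{-4/5}\eta^2\leq c^2D^{4/5}/4$.
For large $D$ it follows that
\[
 \|\Xi_1(\cdot+\ii D^{3/5})\|_2\leq\delta,\qquad
 \|\Xi_2(\cdot-\ii D^{1/10})\|_2\leq\delta,\qquad\delta=e^{-\sqrt D/2}.
\]
The functions $\chi$ and $\chi e^{-\ii\varphi}$ are bounded on horizontal
strips, so each $\Xi_j$ belongs to the Hardy space of the strip between
$\R$ and its line. In such a space, translation by $\ii\beta$ multiplies
the Fourier transform by $e^{-\beta\omega}$, where $\omega$ is the dual
variable. Restricting to $\omega<0$ for $\Xi_1$ and to $\omega>0$ for
$\Xi_2$, we find $\|\Pi_-\Xi_1\|_2\leq\delta$ and
$\|\Pi_+\Xi_2\|_2\leq\delta$. By Cauchy--Schwarz we also have
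\[
 |\Xi_1(\lambda_0)-(\Pi_+\Xi_1)(\lambda_0)|
 \leq\frac\delta{\sqrt{2\pi}}
 \Bigl(\int_{-\infty}^0e^{2(D^{3/5}-1)\omega}\dd\omega\Bigr)^{1/2}
 \leq\frac\delta{\sqrt{4\pi}}.
\]
Use $(\Pi_+\Xi_1,\Pi_-\Xi_2)$ as a competitor in \eqref{eq:extremal} for
$R$. Its norm is at most $1+2\delta$ by \eqref{eq:form} and
\eqref{eq:competitor}, so
\[
 \exp(K'-D^{-1/10})-\delta\leq(1+2\delta)e^K.
\]
Since $K\geq0$, this gives $K'\leq K+D^{-1/10}+3\delta$, and
\eqref{eq:one-sided} follows.
\end{proof}

\subsection{The argument of the half-line transmission}
\label{sec:argument}

Until the end of Section~\ref{sec:strong} we consider sequences
\begin{equation}\label{eq:sequence}
 u_n\in\Sch,\qquad u_n\to u\ \text{ in }L^2,\qquad t_n\to\infty.
\end{equation}
Put $M=\sup_n\|u_n\|_2$, $\rho_n=\rho_{u_n}$, $G_n=G_{u_n}(t_n)$ and
$\Theta_n=\Theta_{u_n}(t_n)$. We abbreviate $t=t_n$ and $h=t_n^{-1/2}$.
The functions $A_t,E_t,K_t,K_0$ now belong to the solution with datum
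$u_n$.

For functions of $z$ depending on $n$ and on an integer $N\geq2$, write
$\phi\approx\psi$ if
\[
 \lim_{N\to\infty}\limsup_{n\to\infty}\,[\phi-\psi]=0.
\]
This relation is preserved by sums, and by multiplication by functions
whose modulus is bounded by a fixed almost everywhere finite function.
We use two criteria. If $\lim_N\limsup_n\|\phi\|_1=0$, then $\phi\approx0$
and $\cH\phi\approx0$. Next, let $\Lambda_n=\cM\rho_n+\cM G_n$. For
$\Lambda\geq1$ the set $\{\Lambda_n>\Lambda\}$ has measure
$O(M^2/\Lambda)$. Hence $\phi\approx0$ as soon as
$\phi\one_{\{\Lambda_n\leq\Lambda\}}\approx0$ for every $\Lambda$.

\begin{proposition}[The phase on all frequency scales]\label{prop:phase}
Under \eqref{eq:sequence},
\begin{equation}\label{eq:phase}
 2\Im\log A_t(2tz,z+\ii Nh)\approx
 -\Theta_n(z)+2\rho_u(z)\log N+\pi\cH\rho_u(z).
\end{equation}
\end{proposition}

\begin{proof}
Put $H=(N-1)h$, so that $tHh=N-1$. By Lemma~\ref{lem:mass}(1),
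\[
 \dd\mu(y,s)=-\frac1\pi\,\partial_yK_0(y,s+\ii h)\dd y\dd s
\]
is a positive measure whose marginal in $s$ has density $P_h*\rho_n$. We
express both sides of \eqref{eq:phase} through $\mu$.

\smallskip
\noindent\emph{Step 1: localization of $\mu$.}
By \eqref{eq:K} and the trace formula,
\[
 \mu\{y>x\}=\int_x^\infty|u_n|^2-\frac1\pi\int E_0(x,s+\ii h)\dd s.
\]
Taking $x=\pm L$ and using \eqref{eq:E}, we obtain
$\mu\{|y|>L\}\leq\int_{|x|>L/2}|u_n|^2+M^2e^{-hL}$. The choice
$L=\sqrt{Nt}$ gives
\begin{equation}\label{eq:omega}
 \omega:=\int\min\Bigl\{1,\frac{|y|}{tH}\Bigr\}\dd\mu
 \lesssim\frac{M^2}{\sqrt N}+\int_{|x|>\sqrt t/2}|u_n|^2.
\end{equation}
Thus $\lim_N\limsup_n\omega=0$.

\smallskip
\noindent\emph{Step 2: the left side.}
Since $Q_{Nh}=Q_H*P_h$, formula \eqref{eq:outer} gives
\[
 \Im\log A_t(2tz,z+\ii Nh)=\int Q_H(z-s)\,(K_t+E_t)(2tz,s+\ii h)\dd s.
\]
We have $|Q_H|\leq1/(2\pi H)$, and \eqref{eq:E} implies
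$\iint E_t(x,s+\ii h)\dd s\dd x\leq\pi M^2/(2h)$. The term containing
$E_t$ therefore has $L^1_z$ norm at most $M^2/(8tHh)=M^2/[8(N-1)]$.

In the other term we replace $K_t(2tz,s+\ii h)$ by $K_0(t(z-s),s+\ii h)$.
On $\{\Lambda_n\leq\Lambda\}$, Proposition~\ref{prop:transport} bounds the
error by
\begin{multline*}
 C_\Lambda\int|Q_H(\eta)|(1+|\eta|/h)^{-1/10}\dd\eta\\
 +\int|Q_H(z-s)|\,\bigl|K_0(t(z-s),s+\ii h)-K_0(3t(z-s),s+\ii h)\bigr|\dd s.
\end{multline*}
The first term is $O_\Lambda(N^{-1/10})$. By Fubini's theorem, the $L^1_z$
norm of the second is
\[
 \pi\int\Bigl(\int_{|y|/(3t)}^{|y|/t}Q_H(\eta)\dd\eta\Bigr)\dd\mu(y,s)
 \lesssim\omega.
\]
With the notation $d=y/t$, we have shown that
\begin{equation}\label{eq:left}
 2\Im\log A_t(2tz,z+\ii Nh)\approx
 \int2\pi Q_H(z-s)\one_{\{z-s<d\}}\dd\mu(y,s).
\end{equation}

\smallskip
\noindent\emph{Step 3: the phase $\Theta_n$.}
For fixed $\beta>0$ we have $u_n^{[\beta\sqrt t]}\to u$ in $L^2$.
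Lemma~\ref{lem:extension} then shows that the part of \eqref{eq:Theta}
between the heights $h$ and $H$ tends to $2\rho_u\log(N-1)$ in $L^1$ as
$n\to\infty$.

In the part $\beta>H$, replace $P_\beta$ by $P_\beta*P_h$. By
\eqref{eq:poisson-step} this costs $O(M^2/N)$ in $L^1$. Apply
\eqref{eq:split} to $u_n\one_{(-X,\infty)}$ at the point $X$, and apply
\eqref{eq:E} at $\pm X$. The result is
\[
 \Bigl\|P_h*\rho_n^{[X]}-\frac{K_0(-X,\cdot+\ii h)-K_0(X,\cdot+\ii h)}\pi\Bigr\|_1
 \leq3\int e^{-2h||x|-X|}|u_n(x)|^2\dd x.
\]
The integral of the right side against $\dd X/X$ over $X>tH$ is at most
$3M^2/(tHh)=O(M^2/N)$. The quotient inside the norm is the marginal
density of $\one_{\{|y|<X\}}\mu$. Taking $X=t\beta$, we conclude that
\begin{equation}\label{eq:right}
 \Theta_n(z)\approx2\rho_u(z)\log N+\int\vartheta_m(z-s)\dd\mu(y,s),
 \qquad m=\max\{H,|d|\},
\end{equation}
where
\[
 \vartheta_m(\eta)=2\int_m^\infty P_\beta(\eta)\frac{\dd\beta}\beta
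 =\frac2{\pi|\eta|}\arctan\frac{|\eta|}m.
\]

\smallskip
\noindent\emph{Step 4: cancellation of the kernels.}
Put $\psi_H=\vartheta_H-\pi|Q_H|=H^{-1}\psi_1(\cdot/H)$. The function
$\psi_1$ is even, bounded, and $O(\eta^{-2})$ at infinity. Its integral
vanishes. Indeed, $\int_0^L\pi Q_1=\log L+o(1)$ as $L\to\infty$, and
$\int_0^L\vartheta_1=\log L+o(1)$ by the identity
$\arctan\eta+\arctan(1/\eta)=\pi/2$. Define a remainder $e_d$ by
\begin{equation}\label{eq:kernels}
 2\pi Q_H\one_{(-\infty,d)}+\vartheta_m
 =\pi Q_H+\psi_H+\pi\sgn(d)(Q_H-Q_m)+e_d.
\end{equation}
We claim that $\|e_d\|_1\lesssim\min\{1,|d|/H\}$. If $|d|\leq H$, then
$m=H$ and $e_d=2\pi Q_H(\one_{(-\infty,d)}-\one_{(-\infty,0)})$, whose norm
is at most $|d|/H$. If $|d|>H$, then $m=|d|$ and
\[
 e_d+\psi_H=
 \begin{cases}
  \vartheta_m+\pi\sgn(d)Q_m=O(1/m),&|\eta|<m,\\
  \vartheta_m-\pi|Q_H|-\pi\sgn(d)(Q_H-Q_m)=O(m/\eta^2),&|\eta|>m.
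 \end{cases}
\]
This proves the claim.

Evaluate \eqref{eq:kernels} at $z-s$ and integrate against $\mu$. The first
term on the right gives $\pi\cH(P_{Nh}*\rho_n)$, which tends to
$\pi\cH\rho_u$ in measure as $n\to\infty$. The second gives
$\psi_H*P_h*\rho_n$, which tends to zero in $L^1$ because $\int\psi_1=0$.
The third gives the Hilbert transform of
\[
 \pi\int\sgn(d)(P_H-P_m)(\cdot-s)\dd\mu(y,s).
\]
Here $\cH$ commutes with the integral because the latter converges
absolutely in $L^2$. The displayed function has $L^1$ norm at most
$2\pi\mu\{|y|>tH\}\leq2\pi\omega$. The fourth term has $L^1$ norm
$O(\omega)$ by the claim. Hence the integrals in \eqref{eq:left} and
\eqref{eq:right} have sum $\approx\pi\cH\rho_u$, which proves
\eqref{eq:phase}.
\end{proof}

\section{Strong asymptotics in ray and Fourier coordinates}
\label{sec:strong}

We now relate the argument of $A$ to the solution. The method is a variant
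of \cite[\S4]{Chen} which uses only one spatial point on each ray.

\subsection{The constant-reflection problem}

Let $\fH=(\zeta+\ii)H^2_+$. This is a closed subspace of
$L^2(P_1\dd\zeta)$. It contains the bounded analytic functions, and
evaluation at points of $\Hp$ is continuous on it. For $|c|<1$ set
\[
 \nu=-\frac{\log(1-|c|^2)}{2\pi},\qquad R=ce^{-\ii\zeta^2},\qquad
 \mathcal V(c)=\sqrt\nu\,2^{-\ii\nu}\unit\bigl(c\,\Gamma(1+\ii\nu)\bigr).
\]
Following \eqref{eq:jump}, we call $(\sA,\sC)$ a \emph{model pair} if the
four functions $\sA$, $\sC$, $\bar\sC+R\sA$ and $\bar\sA+R\sC$ belong to
$\fH$.

\begin{lemma}[The model pairs]\label{lem:model}
There is a model pair $(\sA_c,\sC_c)$ with the following properties.
\begin{enumerate}
\item As $N\to+\infty$, one has $|\sA_c(\ii N)|\to e^{\pi\nu/4}$ and
\begin{equation}\label{eq:model-limit}
 \sqrt2\,N^{1-2\ii\nu}\,\frac{\sC_c(\ii N)}{\overline{\sA_c(\ii N)}}
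 \longrightarrow-e^{\ii\pi/4}\,\overline{\mathcal V(c)}.
\end{equation}
\item Every model pair with $\sC(\ii N)=o(|\sA(\ii N)|)$ equals
$(\gamma\sA_c,\bar\gamma\sC_c)$ for some $\gamma\in\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c=0$ take $(1,0)$. For $c\neq0$, let $D_\varkappa$ be the parabolic
cylinder function, put $\sigma=\sqrt2e^{-3\pi\ii/4}\zeta$, and define
\[
 \sA_c=e^{\sigma^2/4}D_{\ii\nu}(\sigma),\qquad
 \sC_c=q\,e^{\sigma^2/4}D_{\ii\nu-1}(\sigma),\qquad
 q=\frac{\ii\sqrt{2\pi}\,e^{-\pi\nu/2}}{c\,\Gamma(\ii\nu)}.
\]
The identity $|\Gamma(\ii\nu)|^2=\pi/(\nu\sinh\pi\nu)$ gives $|q|^2=\nu$,
and therefore $\mathcal V(c)=-2^{-\ii\nu}\bar q$.

By \cite[\S12.9]{DLMF},
$e^{x^2/4}D_\varkappa(x)=x^\varkappa(1+O(|x|^{-2}))$ for large $x$ with
$|\arg x|\leq\pi/2$. For $\pi/2\leq|\arg x|\leq3\pi/4$ there is an
additional term $O(|e^{x^2/2}x^{-\varkappa-1}|)$. If
$-1\leq\Re\varkappa\leq0$, the function $e^{x^2/4}D_\varkappa(x)$ is thus
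bounded on the sector $|\arg x|\leq3\pi/4$. This sector contains both
$\sigma$ and $\ii\sigma$ when $\Im\zeta\geq0$. In particular
$\sA_c,\sC_c\in\fH$. At $\zeta=\ii N$ we have
$\sigma=\sqrt2Ne^{-\ii\pi/4}$, and (1) follows from the expansion.

For real $\zeta$ we have $\sigma^2/4=\ii\zeta^2/2$ and
$\bar\sigma=-\ii\sigma$. Apply the connection formula \cite[9.248]{GR}
\[
 D_\varkappa(x)=e^{-\ii\pi\varkappa}D_\varkappa(-x)
 +\frac{\sqrt{2\pi}}{\Gamma(-\varkappa)}
   e^{-\ii\pi(\varkappa+1)/2}D_{-\varkappa-1}(\ii x)
\]
at $x=\bar\sigma$. It gives
\begin{align*}
 D_{-\ii\nu}(\bar\sigma)&=e^{-\pi\nu}D_{-\ii\nu}(\ii\sigma)-cq\,D_{\ii\nu-1}(\sigma),\\
 D_{-\ii\nu-1}(\bar\sigma)&=-e^{-\pi\nu}D_{-\ii\nu-1}(\ii\sigma)-\nu^{-1}cq\,D_{\ii\nu}(\sigma).
\end{align*}
Since $|q|^2=\nu$, we obtain
\[
 \bar\sA_c+R\sC_c=e^{-\pi\nu}e^{(\ii\sigma)^2/4}D_{-\ii\nu}(\ii\sigma),\qquad
 \bar\sC_c+R\sA_c=-\bar q\,e^{-\pi\nu}e^{(\ii\sigma)^2/4}D_{-\ii\nu-1}(\ii\sigma).
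\]
Both right sides are bounded and analytic in $\Hp$, so $(\sA_c,\sC_c)$ is
a model pair.

To prove (2), consider the complex vector space
\[
 \mathcal N=\{\Phi\in\fH\times\overline\fH:\
 \Phi_2+R\Phi_1\in\fH,\ \Phi_1+\bar R\Phi_2\in\overline\fH\}.
\]
Suppose that $\Phi\in\mathcal N$ and that $\Phi_1$ and $\Phi_2+R\Phi_1$
vanish at $\ii$. Then $\Xi=\Phi/(\zeta-\ii)$ satisfies
$\Xi_1,\ \Xi_2+R\,\Xi_1\in H^2_+$ and $\Xi_2,\ \Xi_1+\bar R\,\Xi_2\in H^2_-$.
By orthogonality $\|\Xi\|_R=0$, and \eqref{eq:form} forces $\Xi=0$. Hence
$\dim\mathcal N\leq2$. The elements $(\sA_c,\bar\sC_c)$ and
$(\sC_c,\bar\sA_c)$ are independent by (1), so they form a basis. Any
model pair has $(\sA,\bar\sC)\in\mathcal N$, and consequently
\[
 \sA=\gamma\sA_c+\gamma'\sC_c,\qquad
 \sC=\bar\gamma\sC_c+\bar\gamma'\sA_c.
\]
By (1), the hypothesis in (2) implies $\gamma'=0$.
\end{proof}

\begin{lemma}[Convergence to the model]\label{lem:freeze}
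Let $v_n\in\Sch$ satisfy $\cM v_n(0)\leq\Lambda$, where $\Lambda\geq1$.
Suppose that $e^{\ii\zeta^2}r_{v_n}\to c$ and $1/a_{v_n}\to1/a_*$ in
measure, for constants $|c|<1$ and $a_*\in\C\setminus\{0\}$. Let $A_n,f_n$
be the half-line functions of $v_n$ at the origin. Then, for every $N>0$,
one has $\sA_c(\ii N)\neq0$ and
\[
 f_n(\ii N)\,e^{2\ii\Im\log A_n(\ii N)}\longrightarrow
 \sC_c(\ii N)\big/\,\overline{\sA_c(\ii N)}.
\]
\end{lemma}

\begin{proof}
Write $a_n=a_{v_n}$. Since $\int_0^L|v_n|\leq2\Lambda L$, integration by
parts in \eqref{eq:volterra} gives
\begin{equation}\label{eq:f-maximal}
 |f_{v_n}(y,\ii\beta)|\leq4\Lambda(y+1/\beta),\qquad y\geq0.
\end{equation}
In the same way $|g_n(\ii\beta)|\leq4\Lambda/\beta$. On the real axis,
\eqref{eq:splice} yields
\[
 \Bigl|\frac{A_n}{a_n}\Bigr|^2=\frac{1-|g_n|^2}{|1-f_ng_n|^2}
 \leq\Re\frac{1+f_ng_n}{1-f_ng_n}.
\]
The right side extends to a positive harmonic function which is at most
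$5/3$ at $8\ii\Lambda$. Thus $A_n/a_n$ and $A_nf_n/a_n$ are bounded in
$\fH$. Along a subsequence of any given subsequence they converge weakly.
Call the limits $\sA/a_*$ and $\sC/a_*$.

The functions $1/a_n$, $\bar a_n/a_n$ and $r_{v_n}$ are bounded by one and
converge in measure. Multiplication by them therefore preserves weak
convergence in $L^2(P_1\dd\zeta)$. Dividing \eqref{eq:jump} by $a_n$, we
see that
\[
 \frac{\bar a_n}{a_n}\,\overline{\Bigl(\frac{A_nf_n}{a_n}\Bigr)}
   +r_{v_n}\frac{A_n}{a_n}\in\fH,\qquad
 \frac{\bar a_n}{a_n}\,\overline{\Bigl(\frac{A_n}{a_n}\Bigr)}
   +r_{v_n}\frac{A_nf_n}{a_n}\in\fH.
\]
As $\fH$ is weakly closed, $(\sA,\sC)$ is a model pair. Moreover
$1/a_n\to1/a_*$ in $\fH$, so $A_n\to\sA$ and $A_nf_n\to\sC$ pointwise in
$\Hp$. It follows that $|\sA|\geq1$ and
$|\sC(\ii\beta)|\leq4\Lambda|\sA(\ii\beta)|/\beta$. By
Lemma~\ref{lem:model}, $(\sA,\sC)=(\gamma\sA_c,\bar\gamma\sC_c)$ with
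$\gamma\neq0$. The quotient $\sC/\bar\sA$ does not depend on $\gamma$, so
the whole sequence $A_nf_n/\bar A_n$ has the stated limit.
\end{proof}

\subsection{The limiting ray profile}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
If \eqref{eq:main-G} or \eqref{eq:main-F} were not uniform on a compact
set, the error would stay bounded below along some $u_n\to u$ and
$t_n\to\infty$. At a fixed time the error is continuous in the datum, by
Lemma~\ref{lem:extension} and the continuity of the flow. We may thus take
$u_n\in\Sch$. Since $V_{u_n}\to V_u$, it suffices to work under
\eqref{eq:sequence} and to prove, along a subsequence, that the two
profiles are approximated by
\[
 W_n=V_ue^{-\ii\Theta_n}.
\]

Lemma~\ref{lem:extension} and the continuity of translations in
$L^1_{\mathrm{loc}}$ show that
\[
 \int\Bigl(|r_{u_n}(z+h\zeta)-r_u(z)|
 +\bigl|a_{u_n}(z+h\zeta)^{-1}-a_u(z)^{-1}\bigr|\Bigr)P_1(\zeta)\dd\zeta
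\]
tends to zero in $L^1_{\mathrm{loc}}(\dd z)$. Pass to a subsequence along
which it tends to zero for almost every $z$. Let $v_{n,z}$ be the potential
$v(1,\cdot)$ of \eqref{eq:rescale} formed from $u_n$, $t_n$ and $z$, and let
$\phi_{n,N}(z)=\sqrt2\,Nf_{v_{n,z}}(0,\ii N)$. By \eqref{eq:rescaled-data},
$\cM v_{n,z}(0)\leq\Lambda_n(z)$. For almost every $z$,
Lemma~\ref{lem:freeze} therefore applies with $c=r_u(z)$ along the indices
for which $\Lambda_n(z)\leq\Lambda$. Letting $n\to\infty$ and then using
\eqref{eq:model-limit}, we obtain
\[
 \phi_{n,N}(z)\,e^{2\ii\Im\log A_t(2tz,z+\ii Nh)}
 \approx-e^{\ii\pi/4}\,\overline{\mathcal V(r_u(z))}\,N^{2\ii\rho_u(z)}.
\]
Now insert Proposition~\ref{prop:phase}. The powers of $N$ cancel. Since
$e^{\ii\pi\cH\rho_u}=\unit(a_u)$ and $V_u=\mathcal V(r_u)\unit(a_u)$, we
are left with
\begin{equation}\label{eq:phi-limit}
 -e^{\ii\pi/4}\,\overline{\phi_{n,N}}\approx W_n.
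\end{equation}

We compare $\phi_{n,N}$ with the average
\[
 T_{n,N}G_n(z)=N\int_0^\infty e^{-Ny}G_n(z+hy/2)\dd y.
\]
Use the integral equation \eqref{eq:volterra}, the formula for $v(1,y)$ in
\eqref{eq:rescaled-data}, and the bounds $|e^{\ii y^2/4}-1|\leq y$ and
$|f|^2\leq|f|\leq4\Lambda(y+1/N)$. On $\{\Lambda_n\leq\Lambda\}$ they give
\[
 \bigl|\overline{\phi_{n,N}}+T_{n,N}G_n\bigr|(z)
 \lesssim\Lambda N\int_0^\infty e^{-Ny}(y+1/N)\,|v_{n,z}(y)|\dd y
 \lesssim\frac{\Lambda^2}N.
\]
In the last step we used that $e^{-Ny}(y+1/N)$ is decreasing. Together with
\eqref{eq:phi-limit} this proves $e^{\ii\pi/4}T_{n,N}G_n\approx W_n$.

Choose $N_n\to\infty$ so slowly that, with $T_n=T_{n,N_n}$,
\[
 e^{\ii\pi/4}e^{\ii\Theta_n}T_nG_n\longrightarrow V_u\quad\text{in measure}.
\]
We have $\|T_nG_n\|_2\leq\|G_n\|_2=\|u_n\|_2\to\|V_u\|_2$, so the
convergence holds in $L^2$. The Fourier multiplier of $T_n$ is
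$m(\omega)=(1-\ii h\omega/(2N_n))^{-1}$, which satisfies
$|1-m|^2=1-|m|^2$. Consequently
\[
 \|G_n-T_nG_n\|_2^2=\|G_n\|_2^2-\|T_nG_n\|_2^2\longrightarrow0.
\]
Hence $\|e^{\ii\pi/4}G_n-W_n\|_2\to0$.
\end{proof}

\subsection{Passage to the Fourier profile}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We keep the sequence of the preceding proof. By \eqref{eq:fresnel}, it
remains to show that $(e^{-\ii h^2\partial_z^2/4}-1)W_n\to0$ in $L^2$. For
$0\leq\tau\leq1$,
\[
 \Theta_n(\cdot+\tau h)-\Theta_n
 =2\int_1^\infty\bigl(P_{h\beta}(\cdot+\tau h)-P_{h\beta}\bigr)
    *\rho_n^{[\beta\sqrt t]}\,\frac{\dd\beta}\beta.
\]
The convolution has $L^1$ norm $O(M^2/\beta)$. For fixed $\beta$ it tends
to zero in $L^1$, because $\rho_n^{[\beta\sqrt t]}\to\rho_u$ in $L^1$ and
$h\to0$. Thus the left side tends to zero in $L^1$, and so
$\|W_n(\cdot+\tau h)-W_n\|_2\to0$. By Plancherel's theorem and dominated
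convergence,
\[
 \int\min\{1,h^2\omega^2\}|\widehat{W_n}(\omega)|^2\dd\omega
 \lesssim\int_0^1\|W_n(\cdot+\tau h)-W_n\|_2^2\dd\tau\longrightarrow0.
\]
The bound $|e^{\ii h^2\omega^2/4}-1|^2\leq4\min\{1,h^2\omega^2\}$ completes
the proof.
\end{proof}

\section{Classical asymptotics under a logarithmic weight}
\label{sec:weights}

By Theorem~\ref{thm:main}, the remaining questions concern only the direct
scattering transform. The theorem gives $|F_u(t)|\to\sqrt{\rho_u}$ in
$L^2$, so any $W$ in \eqref{eq:classical} or \eqref{eq:nonlocal} has
$|W|^2=\rho_u$. These two properties are therefore equivalent to the
convergence in $L^2$ of
\begin{equation}\label{eq:Z}
 Z^{\mathrm{cl}}_u(t)=e^{\ii\rho_u\log t}F_u(t)
 \qquad\text{and}\qquad
 Z^{\mathrm{nl}}_u(t)=e^{\ii\Psi_t[\rho_u]}F_u(t),
\end{equation}
respectively. Theorem~\ref{thm:weights}(1) now follows from
\eqref{eq:main-F}. In the next two subsections $u$ is fixed,
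$M=\|u\|_2$, and we omit the subscript $u$.

\subsection{Removal of the truncation}

\begin{proof}[Proof of Theorem~\ref{thm:weights}(2)]
It is enough to show that
\[
 \Psi_t[\rho]-\Theta(t)
 =2\int_{t^{-1/2}}^\infty P_\beta*(\rho-\rho^{[t\beta]})\frac{\dd\beta}\beta
\]
tends to zero in measure. Put
$\delta(t)=\sup_{X\geq\sqrt t}\|\rho-\rho^{[X]}\|_1$, which tends to zero
by Lemma~\ref{lem:extension}. The part $\beta>1$ is bounded pointwise by
$\delta(t)$. Two applications of \eqref{eq:split}, at $-X$ and at $X$, give
\[
 \|P_\beta*(\rho-\rho^{[X]})\|_1\leq3\int_{|x|>X/2}|u|^2+2M^2e^{-\beta X}.
\]
The part $t^{-1/2}<\beta<1$ therefore has $L^1$ norm at most
\[
 3\log t\int_{|x|>\sqrt t/2}|u|^2
 +2\int_1^\infty\min\bigl\{\delta(t),2M^2e^{-\beta^2}\bigr\}\frac{\dd\beta}\beta.
\]
The first term tends to zero by \eqref{eq:tail}, and the second by
dominated convergence.
\end{proof}

\subsection{The logarithmic phase}

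Write $\Sigma_\beta\phi=P_\beta*\phi-\phi$. For $t>1$,
\begin{equation}\label{eq:Psi-log}
 \Psi_t[\rho]-\rho\log t
 =2\int_{t^{-1/2}}^1\Sigma_\beta\rho\,\frac{\dd\beta}\beta+\Psi_1[\rho].
\end{equation}
We shall prove convergence in $\cY=L^1(P_1\dd\xi)$, a space which contains
$L^1$ and $L^2$. Since $P_\beta*P_1=P_{1+\beta}\leq(1+\beta)P_1$, the
operators $\Sigma_\beta$, $0<\beta\leq1$, are uniformly bounded on $\cY$.

We need a modulus of continuity for $\rho^{[X]}$ which is polynomial in
$X$, although $a_{u^{[X]}}$ itself may be much larger. It comes from the
classical monotonicity of functions of Hermite--Biehler type \cite{Levin}.

\begin{lemma}[Regularity of a truncated density]\label{lem:truncated}
For all $X,\beta>0$,
\[
 \|\Sigma_\beta\rho^{[X]}\|_\cY\leq\beta(X+M^2).
\]
\end{lemma}

\begin{proof}
Let $a=a_{u^{[X]}}$. Each term of its Volterra series is an integral of
exponentials $e^{\ii\lambda(y_2-y_1+\dots+y_{2k}-y_{2k-1})}$ over
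$-X<y_1<\dots<y_{2k}<X$. Hence $a(\lambda)=\int e^{\ii\lambda y}\dd\varsigma(y)$
for a finite measure $\varsigma$ on $[0,2X]$. Since $|a|\geq1$ in $\Hp$,
both $a'/a$ and $e^{2\ii\lambda X}a^\sharp/a$ are bounded there. The second
function is unimodular on $\R$, so
\[
 |a(\alpha-\ii\beta)|\leq e^{2X\beta}|a(\alpha+\ii\beta)|.
\]
Differentiation at $\beta=0$ gives
$\partial_\beta\log|a(\alpha+\ii\beta)|\geq-X$ on the real axis. This
derivative is the bounded harmonic function $-\Im(a'/a)$, so the inequality
holds throughout $\Hp$. Integrating in $\beta$, we find
$\Sigma_\beta\rho^{[X]}\geq-\beta X/\pi$. Therefore
\[
 \int|\Sigma_\beta\rho^{[X]}|\,P_1
 \leq\frac{2\beta X}\pi+\int\rho^{[X]}(P_{1+\beta}-P_1)
 \leq\frac{2\beta X+\beta M^2}\pi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}(3)]
For $j\geq0$ set $X_j=\exp(2^j)$, $\beta_j=X_j^{-2}$ and
$\epsilon_j^2=\int_{|x|>X_j}|u|^2$. The hypothesis gives
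$\sum_j4^j\epsilon_j^2<\infty$. By \eqref{eq:tail-pointwise} we can write
\[
 \rho=\rho^{[X_j]}+e_j+p_j,\qquad
 \|e_j\|_1\leq\epsilon_j^2,\qquad\|p_j\|_2\leq2\epsilon_j.
\]
Let $\Delta_j=\Sigma_{\beta_{j+1}}-\Sigma_{\beta_j}$. Since
$\rho=P_{\beta_0}*\rho+\sum_j\Delta_j\rho$ in $L^1$, we have $\rho=\phi+p$
with
\[
 \phi=P_{\beta_0}*\rho+\sum_j\Delta_j(\rho^{[X_j]}+e_j),\qquad
 p=\sum_j\Delta_jp_j.
\]
The second series converges in $L^2$, and hence the first converges in
$\cY$.

For $\phi$ the integral in \eqref{eq:Psi-log} converges absolutely. To see
this, let $\|\psi\|_*=\int_0^1\|\Sigma_\beta\psi\|_\cY\dd\beta/\beta$. By
\eqref{eq:poisson-step},
$\|P_{\beta_j}*\psi\|_*\lesssim2^j\|\psi\|_1$. Thus
$\|P_{\beta_0}*\rho\|_*<\infty$ and
$\|\Delta_je_j\|_*\lesssim2^j\epsilon_j^2$. The operators $\Sigma_\beta$
commute, so Lemma~\ref{lem:truncated} gives
\[
 \|\Sigma_\beta\Delta_j\rho^{[X_j]}\|_\cY\lesssim_M X_j\min\{\beta,\beta_j\},
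 \qquad
 \|\Delta_j\rho^{[X_j]}\|_*\lesssim_M2^jX_j^{-1}.
\]
These bounds are summable, and so $\|\phi\|_*<\infty$.

For $p$ we use almost orthogonality. The multipliers
$m_j(\omega)=e^{-\beta_{j+1}|\omega|}-e^{-\beta_j|\omega|}$ of $\Delta_j$
are nonnegative, with sum at most one. They satisfy
\[
 \sum_j4^{-j}m_j(\omega)\lesssim\log^{-2}(e+|\omega|).
\]
Indeed, let $|\omega|\geq e$. If $\beta_{j+1}\leq|\omega|^{-1/2}$, then
$2^{j+3}\geq\log|\omega|$. For the other indices,
$m_j(\omega)\leq\exp(-|\omega|^{1/2})$. By Cauchy--Schwarz,
$|\widehat p|^2\leq(\sum_j4^{-j}m_j)(\sum_j4^j|\widehat{p_j}|^2)$, and
therefore
\[
 \int\log^2(e+|\omega|)\,|\widehat p(\omega)|^2\dd\omega
 \lesssim\sum_j4^j\epsilon_j^2<\infty.
\]
The operator $\int_h^1\Sigma_\beta\dd\beta/\beta$ has multiplier
$-\int_h^1(1-e^{-\beta|\omega|})\dd\beta/\beta$. This is
$O(\log(e+|\omega|))$ uniformly in $h$, and it converges pointwise as
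$h\to0$. So the contribution of $p$ converges in $L^2$.

We have shown that $\Omega_u$ exists as a limit in $\cY$. Condition
\eqref{eq:tail} also holds, so $Z^{\mathrm{nl}}_u(t)\to V_u$ by part (2).
It follows that $Z^{\mathrm{cl}}_u(t)\to V_ue^{\ii\Omega_u}$ in $L^2$.
\end{proof}

\subsection{Solutions with a common final state}

\begin{proof}[Proof of Corollary~\ref{cor:nonunique}]
Choose $q\in C_c^\infty$ with $q\geq0$ and $\int q=M^2$. Let $y_\pm$ be the
solution of $y''=qy$ which equals one near $\pm\infty$. These functions are
convex and at least one. Each is affine and nonconstant near the opposite
end of the line, so they are linearly independent. Put
\[
 y_\theta=\theta y_++(1-\theta)y_-,\qquad u_\theta=y_\theta'/y_\theta.
\]
The functions $u_\theta$ are distinct, real, smooth and $O(1/|x|)$. They
satisfy $u_\theta'+u_\theta^2=q$, and integration gives
$\|u_\theta\|_2=M$.

Fix a real $\lambda\neq0$, and let $\eta$ solve
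$\eta''=(q-\lambda^2/4)\eta$. Near $\pm\infty$ write
$\eta=c_1^\pm e^{\ii\lambda x/2}+c_2^\pm e^{-\ii\lambda x/2}$. With
$\tilde\eta=2(\eta'-u_\theta\eta)/(\ii\lambda)$ we have
\[
 \eta'=u_\theta\eta+\tfrac{\ii\lambda}2\tilde\eta,\qquad
 \tilde\eta'=-u_\theta\tilde\eta+\tfrac{\ii\lambda}2\eta.
\]
Thus $Y=\frac12(\eta+\tilde\eta,\eta-\tilde\eta)^{\mathrm T}$ solves
\eqref{eq:zs} with potential $u_\theta$. Because $u_\theta$ vanishes at
infinity,
\[
 Y=(c_1^\pm e^{\ii\lambda x/2},c_2^\pm e^{-\ii\lambda x/2})^{\mathrm T}+o(1)
 \qquad(x\to\pm\infty).
\]
As $X\to\infty$, the transfer matrix of $u_\theta^{[X]}$ therefore
converges to the matrix $c^-\mapsto c^+$, which depends only on $q$ and
$\lambda$. By Lemma~\ref{lem:extension}, the pair
$(a_{u_\theta},b_{u_\theta})$ is independent of $\theta$.
Theorem~\ref{thm:weights}(3) applies to each $u_\theta$, and its final
state is determined by this pair.
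\end{proof}

\section{Generic failure below the thresholds}
\label{sec:failure}

As in \cite[\S6]{Chen}, we add a potential of size $\epsilon$ at distance
$X$. The uniformity in Theorem~\ref{thm:main} shows that this barely
changes the solution at time $t\sim X$. The correcting factors in
\eqref{eq:Z} do change: the classical phase by about $\epsilon\log X$, and
the nonlocal phase by about $\epsilon^2\log X$.

\subsection{Separated potentials}

Fix a real nonzero $p\in C_c^\infty(-1,0)$. Its Fourier transform is entire,
so $\widehat p\neq0$ almost everywhere.

\begin{lemma}[Effect of a distant potential]\label{lem:bump}
Let $u\in C_c^\infty$, $X_n\to\infty$ and $\epsilon_n\to0$. Put
$u_n=u+\epsilon_np(\cdot-X_n)$ and $t_n=X_n-1$, and let $\kappa>0$.
\begin{enumerate}
\item One has $\|F_{u_n}(t_n)-F_u(t_n)\|_2\to0$.
\item If $\epsilon_n=\kappa/\log X_n$, then, uniformly on $\R$,
\[
 (\rho_{u_n}-\rho_u)\log t_n=\kappa\Re(e^{\ii X_n\xi}c)+o(1),
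 \qquad c=\sqrt{2/\pi}\;r_u\,\overline{\widehat p}.
\]
\item If $\epsilon_n^2=\kappa/\log X_n$, then
$\Psi_{t_n}[\rho_{u_n}]-\Psi_{t_n}[\rho_u]\to\kappa|\widehat p|^2$ in measure.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta\leq1$ the truncations of $u_n$ and $u$ at $t_n\beta$ coincide.
Hence
\[
 \|\Theta_{u_n}(t_n)-\Theta_u(t_n)\|_\infty
 \leq\sup_{X\geq t_n}\|\rho_{u_n}^{[X]}-\rho_u^{[X]}\|_1.
\]
The right side tends to zero by Lemma~\ref{lem:extension}, since both
truncations tend to $u$ in $L^2$, uniformly in $X\geq t_n$. Also
$V_{u_n}\to V_u$. Theorem~\ref{thm:main} on the compact set
$\{u,u_1,u_2,\dots\}$ gives (1).

The Volterra series gives $a_{\epsilon p}=1+O(\epsilon^2)$ and
$b_{\epsilon p}=\epsilon\sqrt{2\pi}\,\widehat p+O(\epsilon^3)$, uniformly
on $\R$. For large $n$, \eqref{eq:composition} then yields
\[
 a_{u_n}=a_u\bigl(1+\pi\epsilon_ne^{\ii X_n\xi}c+O(\epsilon_n^2)\bigr).
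\]
Taking the logarithm of the modulus proves (2).

For (3), apply \eqref{eq:split} to $u_n$ at $X_n/2$. For large $n$ this
point is at distance at least $X_n/4$ from the support of $u_n$, so
\[
 \bigl\|\Psi_{t_n}[\rho_{u_n}-\rho_u-\rho_{\epsilon_np}]\bigr\|_1
 \leq2\|u_n\|_2^2\int_{t_n^{-1/2}}^\infty e^{-\beta X_n/2}\frac{\dd\beta}\beta
 \longrightarrow0.
\]
The functions
$\varrho_n=\epsilon_n^{-2}\rho_{\epsilon_np}
=(2\pi\epsilon_n^2)^{-1}\log(1+|b_{\epsilon_np}|^2)$
converge pointwise to $|\widehat p|^2$ and have integral $\|p\|_2^2$. They
therefore converge in $L^1$. In $\Psi_{t_n}[\varrho_n]/\log t_n$, the part
$\beta>1$ tends to zero uniformly. The part $\beta<1$ is an average of
$P_\beta*\varrho_n$ with respect to probability measures which concentrate
at $\beta=0$, so it tends to $|\widehat p|^2$ in $L^1$. Since
$\epsilon_n^2\log t_n\to\kappa$, this proves (3).
\end{proof}

\subsection{The category argument}

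\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $Z=Z^{\mathrm{cl}}$ in case (1) and $Z=Z^{\mathrm{nl}}$ in case (2).
For fixed $t$ the map $u\mapsto Z_u(t)$ is continuous on $L^2$. The sets
\[
 \mathcal C_T=\{u\in\mathcal X:\|Z_u(t)-Z_u(t')\|_2\leq\|u\|_2
 \text{ for all }t,t'\geq T\},\qquad T=1,2,\dots,
\]
are thus closed. Their union contains every datum for which $Z_u(t)$
converges. We show that each has empty interior.

Suppose otherwise. Compactly supported smooth functions are dense in
$\mathcal X$, so $\mathcal C_T$ has a nonzero interior point
$u\in C_c^\infty$. By Theorem~\ref{thm:weights}, $Z_u(t)$ converges to some
$W$ with $|W|^2=\rho_u$. Choose $X_n\to\infty$ realizing the lower limit in
the hypothesis, and fix $\kappa>0$. Define $u_n$ as in
Lemma~\ref{lem:bump}, using its part (2) in case (1) and its part (3) in
case (2). Then $\epsilon_nw(X_n)\to0$. Since $w\leq w(X_n)$ on the support
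of $p(\cdot-X_n)$, we have $u_n\to u$ in $\mathcal X$, and
$u_n\in\mathcal C_T$ for large $n$. The lemma gives
\[
 Z_{u_n}(t_n)=e^{\ii\kappa\phi_n}W+o_{L^2}(1),
\]
where $\phi_n=\Re(e^{\ii X_n\xi}c)$ in case (1) and
$\phi_n=|\widehat p|^2$ in case (2). In the inequality
$\|Z_{u_n}(t_n)-Z_{u_n}(t')\|_2\leq\|u_n\|_2$, let $n\to\infty$ and then
$t'\to\infty$. We obtain
$\limsup_n\|(e^{\ii\kappa\phi_n}-1)W\|_2\leq\|u\|_2$, that is,
\begin{equation}\label{eq:cosine}
 \liminf_{n\to\infty}\int\rho_u\cos(\kappa\phi_n)\dd\xi
 \geq\tfrac12\|u\|_2^2>0\qquad\text{for every }\kappa>0.
\end{equation}

In case (1), the Jacobi--Anger expansion and the Riemann--Lebesgue lemma
identify the left side as $\int\rho_uJ_0(\kappa|c|)\dd\xi$, where $J_0$ is
the Bessel function. This tends to zero as $\kappa\to\infty$, because
$c\neq0$ almost everywhere on $\{\rho_u>0\}$. In case (2) the left side is
$\int\rho_u\cos(\kappa|\widehat p|^2)\dd\xi$, whose mean over
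$0<\kappa<L$ tends to zero as $L\to\infty$. Both conclusions contradict
\eqref{eq:cosine}. The last assertion of the theorem follows from Baire's
theorem and Theorem~\ref{thm:weights}.
\end{proof}

\appendix
\section{Comparison with the classical coefficient}

This appendix is a check on the constants and is not used in the proofs.
The spectral variable $k$ of \cite{Chen} is $-\lambda/2$, and the density
$\rho_u$ is the same in both papers. In our notation the reflection
coefficient of Deift and Zhou is $b_u/\bar a_u$.

Let $u\in\Sch$, and let $\gamma_E$ be Euler's constant. The operator
$\Psi_t$ has multiplier
\[
 2\int_{t^{-1/2}}^\infty e^{-\beta|\omega|}\frac{\dd\beta}\beta
 =\log t-2(\gamma_E+\log|\omega|)+O(|\omega|t^{-1/2}).
\]
Hence $\widehat{\Omega_u}=2(\gamma_E+\log|\omega|)\widehat{\rho_u}$. The
Deift--Zhou formula, in the form recorded in \cite[Lemma~3.3]{Chen}, assigns
to the final state the argument
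\[
 -2\int_{-\infty}^\xi\log(\xi-s)\rho_u'(s)\dd s
 +\arg\frac{b_u}{\bar a_u}+\arg\Gamma(\ii\rho_u)+\frac\pi2-\rho_u\log2.
\]
By \cite[Lemma~6.3]{Chen}, the integral term acts on $\rho_u$ with
multiplier $2(\gamma_E+\log|\omega|)+\ii\pi\sgn\omega$. It therefore equals
$\Omega_u-\pi\cH\rho_u=\Omega_u-\arg a_u$. The displayed argument reduces to
\[
 \Omega_u+\arg b_u+\arg\Gamma(1+\ii\rho_u)-\rho_u\log2,
\]
which is the argument of $V_ue^{\ii\Omega_u}$, in agreement with
Theorem~\ref{thm:weights}(3).

\end{document}
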